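\documentclass[a4paper,10pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,enumerate,a4wide}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\HH}{\mathscr{H}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\sgn}{sgn}

\title{Infinitely many closed geodesics on complex projective spaces\\ via iteration theory}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
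\maketitle

\begin{abstract}
A classical problem asks whether every closed Riemannian manifold of dimension at least two carries infinitely many closed geodesics. The criterion of Gromoll and Meyer does not apply to the complex projective spaces. We solve the problem for these spaces, with no assumption on the metric.

More generally, we find infinitely many geometrically distinct contractible closed geodesics whenever the Euler characteristic is non-zero and some class in $H^2(M;\Z_2)$ is non-zero on a sphere. It follows that the answer is affirmative for every closed simply connected manifold with positive second Betti number. The proof compares each sublevel set of the energy with the one containing its $p$-th iterates. It combines Bott's iteration formula, Smith theory with twisted coefficients, and a signature associated with the reversal of time.
\end{abstract}

\section*{Introduction and main results}

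Let $(M,g)$ be a closed connected smooth Riemannian manifold and let $\T=\R/\Z$. The closed geodesics of $g$ are the non-constant critical points of the \emph{energy functional}
\[
E(\gamma)=\int_0^1|\dot\gamma(s)|^2\,ds,\qquad \gamma\in W^{1,2}(\T,M).
\]
A closed geodesic $c$ comes with its \emph{iterates} $c^m(s)=c(ms)$, $m\in\Z\setminus\{0\}$, which are different critical points with the same image. Two closed geodesics are called \emph{geometrically distinct} if their images differ. The \emph{closed geodesic problem} asks whether there are always infinitely many geometrically distinct ones when $\dim M\geq2$; see \cite{Kli78} and the list of problems \cite{Yau82}.

The main difficulty is to tell new geodesics from iterates of old ones. D.~Gromoll and W.~Meyer \cite{GM69b} overcame it for simply connected manifolds whose free loop space has unbounded Betti numbers. By M.~Vigu\'e-Poirrier and D.~Sullivan \cite{VS76}, the rational Betti numbers are unbounded exactly when the algebra $H^*(M;\Q)$ needs at least two generators. The complex projective spaces $\CP^m$ are therefore left out, and a change of field does not help \cite{Zil77}. For $\CP^1=S^2$ the problem was solved by V.~Bangert \cite{Ban93} and J.~Franks \cite{Fra92}; see also N.~Hingston \cite{Hin93}.

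Our first result covers all the complex projective spaces.

\begin{thmA}
Let $M$ be a closed connected manifold such that
\begin{enumerate}[(i)]
\item $\chi(M)\neq0$;
\item there are $w\in H^2(M;\Z_2)$ and $f:S^2\to M$ with $f^*w\neq0$.
\end{enumerate}
Then every Riemannian metric on $M$ has infinitely many geometrically distinct contractible closed geodesics. In particular this holds for every Riemannian metric on $\CP^m$, $m\geq1$.
\end{thmA}

No hypothesis is made on the fundamental group, on the curvature or on the non-degeneracy of the geodesics. Together with the theorem of Gromoll and Meyer, Theorem~A gives our second result.

\begin{thmB}
Let $M$ be a closed manifold with finite fundamental group whose universal cover has positive second Betti number. Then every Riemannian metric on $M$ has infinitely many geometrically distinct closed geodesics.
\end{thmB}

Theorem~B applies, for instance, to all closed simply connected symplectic manifolds of positive dimension and to all closed simply connected four-manifolds which are not homotopy spheres.

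We now place these statements among earlier results. For $m=1$ Theorem~A is the theorem of Bangert and Franks, of which we obtain a different proof. For $m\geq2$, infinitely many closed geodesics were known to exist for generic metrics, through the work of Hingston \cite{Hin84} and H.-B.~Rademacher \cite{Rad89,Rad94}. H.~Duan and Y.~Long \cite{DL10} found two closed geodesics for every metric on a simply connected four-manifold, and Duan, Long and W.~Wang \cite{DLW16} found two for every bumpy metric in any dimension. We know of no earlier proof of infinitude for an arbitrary metric on any $\CP^m$ with $m\geq2$; the general argument proposed in \cite{Kli78} is regarded as incomplete. The theorems fail for non-reversible Finsler metrics, since the Katok examples on $\CP^m$ have finitely many closed geodesics \cite{Zil83}. Our method needs $\pi_2(M)\neq0$, and we make no claim about $2$-connected manifolds, such as the spheres of dimension at least three.

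One ingredient is a classical principle, also used by V.~Barutello, R.~D.~Jadanza and A.~Portaluri \cite{BJP16} to follow the Morse indices of all the iterates of the Lagrangian circular orbit. By the formulas of R.~Bott \cite{Bot56} and Long \cite{Lon02}, the second variation at a $k$-th iterate splits according to the $k$-th roots of unity, and the original orbit is the summand belonging to the root $1$. Locally, this bounds the homology carried by the iterates of a geodesic, as Gromoll and Meyer showed. Its global counterpart is that the loops of energy less than $t^2$ form the fixed set of the group of $p$-th roots of unity acting on the loops of energy less than $p^2t^2$.

Three further ideas are taken from the literature. The localisation theorem for this action was applied to closed geodesics by Hingston \cite{Hin84}. P.~Albers, U.~Frauenfelder and A.~Oancea \cite{AFO17} discovered that a class as in (ii) yields a local system for which the homology of the loop space vanishes. Playing the Smith inequality against a uniform bound on the life of homology classes is the strategy of E.~Shelukhin \cite{She22} for the Hofer--Zehnder conjecture. It was carried over to Reeb flows by E.~\c{C}ineli, V.~Ginzburg and B.~G\"urel \cite{CGG24}, from whom we take the device of propagating the maximal dimension of the filtered homology. What we add is the use of the \emph{equality} case of the Smith inequality together with the reversal of time.

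In outline, if there are finitely many closed geodesics, then the twisted cohomology of the sublevel sets has bounded dimension. The Smith inequality must then be an equality on a long interval of levels. On such an interval the cohomology is forced to drift towards higher degrees. On the other hand, no closed geodesic is its own reverse, and this keeps a class in one fixed degree when $\chi(M)\neq0$. The two conclusions are incompatible.

Section~\ref{sec:loop} introduces the twisted cohomology and bounds the life of its classes. Section~\ref{sec:iteration} treats the contribution of the iterates, and Section~\ref{sec:smith} the Smith inequality. The theorems are proved in Section~\ref{sec:proof}. Appendix~\ref{app:loc} contains the finite-dimensional reduction needed for localisation.

\tableofcontents

\section{The loop space and its twisted cohomology}\label{sec:loop}

In this section we fix the notation and prove that twisted cohomology classes have a bounded life. Only hypothesis (ii) of Theorem~A is used.

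\subsection{Sublevel sets and symmetries}

Let $\Lambda\subset W^{1,2}(\T,M)$ be the Hilbert manifold of contractible loops. We identify $M$ with the set of constant loops, and for $t>0$ we put
\[
\Lambda^t=\{\gamma\in\Lambda \mid E(\gamma)<t^2\}.
\]
A number $t>0$ is a \emph{critical level} if it is the length of a contractible closed geodesic, and is \emph{regular} otherwise. Positive integer multiples of critical levels are critical.

The functional $E$ satisfies the Palais--Smale condition. Hence $\Lambda^s\subset\Lambda^t$ is a homotopy equivalence if $[s,t]$ contains no critical level, and so is $M\subset\Lambda^t$ for small $t$; see \cite{Kli78}.

The group $O(2)$ acts continuously on $\Lambda$ by reparametrisation and preserves $E$. It is generated by the rotations $\gamma\mapsto\gamma(\cdot+\theta)$, $\theta\in\T$, and by the \emph{reversal}
\[
(r\gamma)(s)=\gamma(-s).
\]
Throughout the paper $p$ is an odd prime and $G\subset\T$ is the subgroup of order $p$.

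\subsection{A double cover}

A \emph{capping} of $\gamma\in\Lambda$ is a continuous map $D$ from the closed unit disc to $M$ with $D(e^{2\pi is})=\gamma(s)$. Two cappings are equivalent if $w$ vanishes on the sphere obtained by gluing them. By (ii) every $\gamma$ has exactly two classes of cappings. The pairs $(\gamma,[D])$ thus form a double cover $\widetilde\Lambda\to\Lambda$, whose deck involution we call $\iota$. We write $\widetilde A$ for the preimage of a set $A\subset\Lambda$.

The group $O(2)$ acts on the disc, and $w$ does not see orientations. Therefore the action lifts to $\widetilde\Lambda$ and commutes with $\iota$. The iteration map lifts as well:
\begin{equation}\label{eq:psi}
\psi(\gamma,[D])=\bigl(\gamma^p,[z\mapsto D(z^p)]\bigr).
\end{equation}
Indeed, the sphere formed by two cappings gets composed with a map of degree $p$. Since $p$ is odd, $\psi$ is well defined and commutes with $\iota$.

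\begin{defn}
For $A'\subset A\subset\Lambda$, the \emph{twisted cohomology} $\HH^k(A,A')$ is the $(-1)$-eigenspace of $\iota$ in $H^k(\widetilde A,\widetilde A';\F_p)$. If $A$ and $A'$ are $G$-invariant, then $\HH^k_G(A,A')$ is the $(-1)$-eigenspace of $\iota$ in the Borel cohomology $H^k_G(\widetilde A,\widetilde A';\F_p)$.
\end{defn}

These groups are natural direct summands of ordinary cohomology groups. They inherit excision and the usual exact and spectral sequences.

We form Borel cohomology with a contractible space on which the dihedral group generated by $G$ and $r$ acts freely. Then $r$ acts as an involution on both $\HH^k$ and $\HH^k_G$ of any $O(2)$-invariant pair.

\begin{defn}
Let $V$ be a finite-dimensional $\F_p$-vector space on which $r$ acts as a linear involution. Its \emph{signature} is the integer
\[
\sgn V=\dim\ker(r-1)-\dim\ker(r+1).
\]
\end{defn}

As $p$ is odd, the signature is additive in short exact sequences and multiplicative under tensor products. It vanishes if $V$ is the direct sum of two subspaces exchanged by $r$.

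\subsection{Vanishing after a bounded delay}

The next statement is a quantitative form of the vanishing theorem of \cite{AFO17}. We give a direct proof.

\begin{prop}\label{prop:delay}
There is a constant $C>0$, independent of $p$, such that the restriction
\[
\HH^*(\Lambda^t)\longrightarrow\HH^*(\Lambda^s)
\]
is zero whenever $s>0$ and $t\geq s+C$.
\end{prop}

\begin{proof}
For an open set $W\subset M$ let $\Lambda^t_W=\{\gamma\in\Lambda^t\mid\gamma(0)\in W\}$. We say that an open set $V\subset M$ has \emph{delay} $c$ if
\[
\HH^*(\Lambda^{t+c}_W)\longrightarrow\HH^*(\Lambda^t_W)
\]
is zero for every open $W\subset V$, every $t>0$ and every odd prime $p$. This property persists when $c$ is increased.

\emph{Step 1: every $x_0\in M$ has a neighbourhood with finite delay.} Take a smooth map $\sigma:[0,1]^2\to M$ which sends the boundary to $x_0$ and represents a sphere on which $w$ is non-zero. For $x$ in a small closed ball $\overline V$ about $x_0$, choose diffeomorphisms $\phi_x$ of $M$ which are isotopic to the identity, depend smoothly on $x$ and satisfy $\phi_x(x_0)=x$. The loops
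\[
\sigma_{x,\theta}=\phi_x\circ\sigma(\theta,\cdot),\qquad\theta\in[0,1],
\]
are based at $x$ and are constant for $\theta=0,1$. Their energy is at most $c^2$ for some $c>0$.

Fix $t>0$ and an open set $W\subset V$, and put $\eps=c/(t+c)$. For $\gamma\in\Lambda^t_W$, let $h_\theta(\gamma)$ be the loop which runs through $\gamma$ during $[0,1-\eps]$ and through $\sigma_{\gamma(0),\theta}$ during $[1-\eps,1]$, both linearly rescaled. Then
\[
E\bigl(h_\theta(\gamma)\bigr)=\frac{E(\gamma)}{1-\eps}+\frac{E(\sigma_{\gamma(0),\theta})}{\eps}<t(t+c)+c(t+c)=(t+c)^2 .
\]
So $h_\theta$ maps $\Lambda^t_W$ into $\Lambda^{t+c}_W$. Moreover $h_0=h_1$, and shrinking $\eps$ to $0$ deforms $h_0$ into the inclusion $j:\Lambda^t_W\to\Lambda^{t+c}_W$.

We obtain a homotopy from $j$ to itself, during which every loop sweeps out a cycle on which $w$ is non-zero. Its lift to the double cover joins the inclusion $\tilde\jmath$ to $\iota\circ\tilde\jmath$. Hence $\tilde\jmath^{\,*}=\tilde\jmath^{\,*}\iota^*$. On the $(-1)$-eigenspace this reads $\tilde\jmath^{\,*}=-\tilde\jmath^{\,*}$, so $\tilde\jmath^{\,*}$ vanishes there.

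\emph{Step 2: if $V_1$ and $V_2$ have delay $c$, then $V_1\cup V_2$ has delay $2c$.} Let $W\subset V_1\cup V_2$ be open, put $W_i=W\cap V_i$, and take $\xi\in\HH^k(\Lambda^{t+2c}_W)$. The restriction of $\xi$ to $\Lambda^{t+c}_W$ vanishes over $W_1$ and over $W_2$. By the Mayer--Vietoris sequence it is the coboundary of a class $\eta\in\HH^{k-1}(\Lambda^{t+c}_{W_1\cap W_2})$. The class $\eta$ restricts to zero on $\Lambda^t_{W_1\cap W_2}$. By naturality of the coboundary, $\xi$ restricts to zero on $\Lambda^t_W$.

Since $M$ is compact, the two steps show that $M$ has finite delay.
\end{proof}

\section{Iteration theory and critical groups}\label{sec:iteration}

Our aim here is to control the change of the twisted cohomology at a critical level. From now until the end of the proof of Theorem~A we assume, for the sake of contradiction:
\begin{itemize}
\item[(F)] \emph{There are only finitely many geometrically distinct contractible closed geodesics.}
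\end{itemize}

Let $c_1,\dots,c_q$ be prime closed geodesics parametrising their images. Each $c_i$ has finite order in $\pi_1(M)$. Every closed geodesic of finite order has a contractible iterate, and so is a rotation of some $c_i^m$ with $m\in\Z\setminus\{0\}$. In particular all the circles $\T\cdot c_i^m$ are isolated in the critical set of $E$. Those contained in $\Lambda$ will be called \emph{critical circles}.

Since $c_i^m$ has $|m|$ times the length of $c_i$, there is an integer $N$ such that
\begin{equation}\label{eq:N}
\text{any interval of length $1$ contains the levels of at most $N$ critical circles.}
\end{equation}

\subsection{Crossing a critical level}

Let $s<\kappa<t$, where $\kappa$ is the only critical level in $[s,t]$. For the critical circles $\Gamma$ of level $\kappa$ choose pairwise disjoint $\T$-invariant tubular neighbourhoods $U_\Gamma$ with $rU_\Gamma=U_{r\Gamma}$. Put $U_\Gamma^-=U_\Gamma\cap\Lambda^\kappa$.

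The basic lemma of Morse theory for isolated critical circles (see \cite{GM69b,Kli78}), applied to the lift of $E$ to $\widetilde\Lambda$, says that the inclusions
\[
\bigsqcup_\Gamma\,(U_\Gamma^-\cup\Gamma,\,U_\Gamma^-)\longrightarrow(\Lambda^t,\Lambda^\kappa)\longleftarrow(\Lambda^t,\Lambda^s)
\]
induce isomorphisms on the cohomology of the double covers. These maps are $O(2)$-equivariant, so they also induce isomorphisms on Borel cohomology. Thus
\begin{equation}\label{eq:split}
\HH^k(\Lambda^t,\Lambda^s)\cong\bigoplus_\Gamma\HH^k(U_\Gamma^-\cup\Gamma,U_\Gamma^-),\qquad
\HH^k_G(\Lambda^t,\Lambda^s)\cong\bigoplus_\Gamma\HH^k_G(U_\Gamma^-\cup\Gamma,U_\Gamma^-),
\end{equation}
and $r$ carries the summand of $\Gamma$ onto that of $r\Gamma$.

\subsection{Bott's formula and the iterates}

The following bound is due to Gromoll and Meyer. We recall its derivation because we need it to be uniform in $p$.

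\begin{lem}\label{lem:GM}
There is an integer $\beta$ such that $\dim\HH^*(U_\Gamma^-\cup\Gamma,U_\Gamma^-)\leq\beta$ for every critical circle $\Gamma$ and every odd prime $p$.
\end{lem}

\begin{proof}
Write $\Gamma=\T\cdot c^m$, where $m\geq1$ and $c$ is one of the $c_i$ or its reverse. Let $S$ be a small ball transverse to $\Gamma$ at $c^m$ and invariant under its stabiliser. Put $S^-=S\cap\Lambda^\kappa$, where $\kappa$ is the level of $\Gamma$.

The pair $(U_\Gamma^-\cup\Gamma,U_\Gamma^-)$ fibres over the circle $\Gamma$ with fibre $(S^-\cup\{c^m\},S^-)$, and the double cover is trivial over $S$. By the Wang sequence, the dimension in the statement is at most
\[
2\dim H^*(S^-\cup\{c^m\},S^-;\F_p).
\]

We now use two results of Gromoll and Meyer, which hold over $\Z$.
\begin{enumerate}[(a)]
\item (Shifting theorem \cite{GM69a}.) The group $H_*(S^-\cup\{c^m\},S^-;\Z)$ is, up to a shift of degree by the Morse index, the local homology of the restriction of $E$ to a \emph{characteristic submanifold} of $S$. The dimension of this submanifold is the nullity $\nu(c^m)$ of $E|_S$. The group is finitely generated, being the local homology of an isolated critical point in finite dimension.
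\item (\cite{GM69b}.) If $k$ divides $m$ and $\nu(c^k)=\nu(c^m)$, then the iteration map sends a characteristic submanifold of $c^k$ onto one of $c^m$. It multiplies $E$ by a positive constant.
\end{enumerate}

Let $P$ be the linearised Poincar\'e map of $c$. Bott's formula for the nullity \cite{Bot56} reads
\[
\nu(c^m)=\sum_{\omega^m=1}\dim_\C\ker(P-\omega I).
\]
Let $k(m)$ be the least common multiple of the orders of those eigenvalues of $P$ which are $m$-th roots of unity, with $k(m)=1$ if there is none. Then $k(m)$ divides $m$ and $\nu(c^{k(m)})=\nu(c^m)$. Moreover $k(m)$ takes only finitely many values.

By (a) and (b), only finitely many finitely generated groups occur as $H_*(S^-\cup\{c^m\},S^-;\Z)$, up to shift. The universal coefficient theorem gives a bound independent of $m$ and $p$.
\end{proof}

In particular the groups in \eqref{eq:split} are finite-dimensional in each degree, and $\HH^*(\Lambda^t)$ has finite total dimension. For regular $t$ we put
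\[
d(t)=\dim\HH^*(\Lambda^t).
\]
This function depends on $p$ and is locally constant on the set of regular levels.

\begin{prop}\label{prop:bound}
There is an integer $B$, independent of $p$, such that $d(t)\leq B$ for every regular $t$.
\end{prop}

\begin{proof}
If $t>C+1$, choose a regular $s\in[t-C-1,t-C]$. By Proposition~\ref{prop:delay} the map $\HH^*(\Lambda^t,\Lambda^s)\to\HH^*(\Lambda^t)$ is onto. By \eqref{eq:N}, \eqref{eq:split} and Lemma~\ref{lem:GM}, its domain has dimension at most $\beta N(C+2)$.

If $t\leq C+1$, the same count gives $d(t)\leq\dim H^*(M;\F_p)+\beta N(C+2)$. The first term is at most the number of simplices in a triangulation of $M$.
\end{proof}

\section{Smith theory for the sublevel sets}\label{sec:smith}

We now compare the levels $t$ and $t/p$. We call the odd prime $p$ \emph{admissible} if it does not divide the order of any $c_i$ in $\pi_1(M)$. All but finitely many primes are admissible, and in this section $p$ is one of them.

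\subsection{The Smith inequality and its equality case}

\begin{lem}\label{lem:fixed}
The map $\psi$ of \eqref{eq:psi} is a homeomorphism from $\widetilde{\Lambda}^{t/p}$ onto the fixed set of $G$ in $\widetilde\Lambda^t$.
\end{lem}

\begin{proof}
A loop fixed by $G$ has the form $\gamma^p$ for a unique loop $\gamma$, and $E(\gamma^p)=p^2E(\gamma)$. Suppose that $\gamma^p$ is contractible and $\gamma$ is not. Then $\gamma$ has order $p$ in $\pi_1(M)$. A shortest loop in its free homotopy class is a closed geodesic of finite order, hence a rotation of some $c_i^m$. So $p$ divides the order of $c_i$, which is excluded. This proves the claim in $\Lambda$.

The group $G$ has odd order, so it fixes both points of the fibre over a fixed loop. Since $\psi$ commutes with $\iota$, it is a bijection on fibres.
\end{proof}

Let $\Phi^t\subset\Lambda^t$ be the fixed set of $G$. The space $H^i(BG;\F_p)$ is one-dimensional for every $i\geq0$, and multiplication by a generator $u$ of $H^2(BG;\F_p)$ is injective. By Lemma~\ref{lem:fixed},
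\begin{equation}\label{eq:fixed}
\HH^*_G(\Phi^t)\cong H^*(BG;\F_p)\otimes\HH^*(\Lambda^{t/p}).
\end{equation}
The localisation theorem, recalled in Appendix~\ref{app:loc}, states that
\begin{equation}\label{eq:loc}
\HH^k_G(\Lambda^t)\longrightarrow\HH^k_G(\Phi^t)\quad\text{is an isomorphism for all large $k$.}
\end{equation}

The group $G$ lies in the connected group $\T$, so it acts trivially on $\HH^*(\Lambda^t)$. The spectral sequence of the Borel construction therefore takes the form
\begin{equation}\label{eq:ss}
E_2^{i,j}=H^i(BG;\F_p)\otimes\HH^j(\Lambda^t)\ \Longrightarrow\ \HH^{i+j}_G(\Lambda^t).
\end{equation}
It is compatible with $r$, which acts on both factors of $E_2$.

\begin{prop}\label{prop:smith}
If $t$ is regular, then $t/p$ is regular and $d(t)\geq d(t/p)$. If equality holds, then:
\begin{enumerate}[(i)]
\item the spectral sequence \eqref{eq:ss} degenerates at $E_2$; in particular the natural map $\HH^k_G(\Lambda^t)\to\HH^k(\Lambda^t)$ is onto for every $k$;
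\item the restriction $\HH^k_G(\Lambda^t)\to\HH^k_G(\Phi^t)$ is injective for every $k$.
\end{enumerate}
\end{prop}

\begin{proof}
The level $t/p$ is regular because multiples of critical levels are critical. In each large total degree $k$, the page $E_2$ has dimension $d(t)$. By \eqref{eq:fixed} and \eqref{eq:loc}, the limit has dimension $d(t/p)$. This proves the inequality.

In the case of equality, all differentials vanish in large total degrees. Suppose that some differential is non-zero and take the first page on which this happens. That page equals $E_2$, on which $u$ acts injectively. Multiplication by a high power of $u$ then gives a non-zero differential in large total degree, a contradiction. This proves (i).

By (i), $u$ acts injectively on $E_\infty$ and hence on $\HH^*_G(\Lambda^t)$. If $\xi$ restricts to zero on $\Phi^t$, then so does $u^l\xi$ for every $l$. For large $l$, \eqref{eq:loc} gives $u^l\xi=0$. Hence $\xi=0$.
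\end{proof}

\subsection{Long intervals of equality}

Since $d$ is bounded, the inequality cannot always be strict. The next proposition makes this precise.

\begin{prop}\label{prop:window}
There is an open interval $J\subset(0,\infty)$ of length at least $p/(N+1)$ such that:
\begin{enumerate}[(i)]
\item $d(t)=d(t/p)$ for every regular $t\in J$;
\item for all regular $s<t$ in $J$ and every $k$, the restriction $\HH^k_G(\Lambda^t)\to\HH^k_G(\Lambda^s)$ is injective.
\end{enumerate}
\end{prop}

\begin{proof}
By Proposition~\ref{prop:bound}, $d$ attains its maximum $d_{\max}$. It does so on an open interval $I$ of regular levels. By Proposition~\ref{prop:smith} and induction on $l$, we have $d(t)=d_{\max}$ for every regular $t\in p^lI$ and every $l\geq0$.

Choose $l$ so that $p^lI$ has length greater than $1$. By \eqref{eq:N} it contains an open interval $I'$ of length $1/(N+1)$ consisting of regular levels. Put $J=pI'$. For regular $t\in J$ both $d(t)$ and $d(t/p)$ equal $d_{\max}$, which gives (i).

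Let $s<t$ be regular levels in $J$ and consider the commutative square of restrictions
\[
\begin{array}{ccc}
\HH^k_G(\Lambda^t)&\longrightarrow&\HH^k_G(\Phi^t)\\[2pt]
\downarrow&&\downarrow\\[2pt]
\HH^k_G(\Lambda^s)&\longrightarrow&\HH^k_G(\Phi^s).
\end{array}
\]
The upper arrow is injective by Proposition~\ref{prop:smith}(ii). The right-hand arrow is an isomorphism by \eqref{eq:fixed}, because $[s/p,t/p]\subset I'$ contains no critical level. So the left-hand arrow is injective.
\end{proof}

\section{The reversal of time and the proof of the main results}\label{sec:proof}

So far $r$ has only been carried along. We now use it to find a degree in which the twisted cohomology is non-zero at every regular level of $J$.

\subsection{The signature of the reversal}

\begin{lem}\label{lem:sgn}
Let $s<t$ be regular levels with exactly one critical level between them. Then for every $k$
\[
\sgn\HH^k(\Lambda^t,\Lambda^s)=\sgn\HH^k_G(\Lambda^t,\Lambda^s)=0 .
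\]
\end{lem}

\begin{proof}
No critical circle is invariant under $r$. Otherwise a closed geodesic $c$ would satisfy $c(-x)=c(x+\theta)$ for some $\theta$ and all $x$. Differentiating at $x=-\theta/2$ would give $\dot c(\theta/2)=0$, which is impossible. Hence $r$ exchanges the summands in \eqref{eq:split} in pairs.
\end{proof}

For regular $t$ we write $b_k(t)=\sgn\HH^k(\Lambda^t)$.

\begin{lem}\label{lem:euler}
For every regular $t$ we have $\sum_k(-1)^kb_k(t)=\chi(M)$.
\end{lem}

\begin{proof}
Over the constant loops the double cover is trivialised by the constant cappings, and $r$ acts as the identity. For small $t$ we thus have $\HH^*(\Lambda^t)\cong H^*(M;\F_p)$ with trivial action of $r$, and the formula holds. By Lemma~\ref{lem:sgn} and the exact sequence of the pair, the alternating sum does not change across a critical level.
\end{proof}

On $J$ each term of this sum is constant.

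\begin{prop}\label{prop:frozen}
Let $p$ be admissible and let $J$ be as in Proposition~\ref{prop:window}. For every $k$, the integer $b_k(t)$ is the same for all regular $t\in J$.
\end{prop}

\begin{proof}
Let $s<t$ be regular levels in $J$ with exactly one critical level between them. By Proposition~\ref{prop:window}(ii), the exact sequence of the pair breaks into short exact sequences
\[
0\longrightarrow\HH^k_G(\Lambda^t)\longrightarrow\HH^k_G(\Lambda^s)\longrightarrow\HH^{k+1}_G(\Lambda^t,\Lambda^s)\longrightarrow0,
\]
compatible with $r$. The last term has signature zero by Lemma~\ref{lem:sgn}. Hence $\sgn\HH^k_G(\Lambda^t)$ is the same for all regular $t\in J$.

Put $\epsilon_i=\sgn H^i(BG;\F_p)$, so that $\epsilon_0=1$. For regular $t\in J$ the spectral sequence \eqref{eq:ss} degenerates, and therefore
\[
\sgn\HH^k_G(\Lambda^t)=b_k(t)+\sum_{j<k}\epsilon_{k-j}\,b_j(t).
\]
The claim follows by induction on $k$.
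\end{proof}

\subsection{Proof of Theorems A and B}

\begin{proof}[Proof of Theorem A]
Assume (F). The constants $C$, $N$ and $B$ do not depend on $p$, so we can choose an admissible prime with
\[
p>(N+1)(B+2)(C+1).
\]
The interval $J$ of Proposition~\ref{prop:window} is then longer than $(B+2)(C+1)$. Hence it contains regular levels
\[
t_0<t_1<\dots<t_{B+1},\qquad t_{i+1}-t_i\geq C .
\]

Since $\chi(M)\neq0$, Lemma~\ref{lem:euler} provides a degree $k$ with $b_k(t_0)\neq0$. By Proposition~\ref{prop:frozen}, $b_k(t_i)\neq0$ for every $i$. In particular
\begin{equation}\label{eq:nonzero}
\HH^k(\Lambda^{t_i})\neq0\qquad\text{for every }i .
\end{equation}

Put $A_i=\dim\HH^k_G(\Lambda^{t_i})$. By \eqref{eq:ss} we have $A_0\leq d(t_0)\leq B$. For $0\leq i\leq B$ consider the commutative square
\[
\begin{array}{ccc}
\HH^k_G(\Lambda^{t_{i+1}})&\longrightarrow&\HH^k(\Lambda^{t_{i+1}})\\[2pt]
\downarrow&&\downarrow\\[2pt]
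\HH^k_G(\Lambda^{t_i})&\longrightarrow&\HH^k(\Lambda^{t_i}).
\end{array}
\]
Three of its arrows are known:
\begin{itemize}
\item the right-hand arrow is zero, by Proposition~\ref{prop:delay};
\item the left-hand arrow is injective, by Proposition~\ref{prop:window}(ii);
\item the lower arrow is onto, by Propositions~\ref{prop:window}(i) and~\ref{prop:smith}(i).
\end{itemize}
So $\HH^k_G(\Lambda^{t_{i+1}})$ embeds in the kernel of the lower arrow. With \eqref{eq:nonzero} this gives
\[
A_{i+1}\leq A_i-\dim\HH^k(\Lambda^{t_i})\leq A_i-1 .
\]
It follows that $A_{B+1}\leq-1$, which is absurd. Thus (F) is false.

Finally, $\chi(\CP^m)=m+1$, and the generator of $H^2(\CP^m;\Z_2)$ is non-zero on a projective line. So $\CP^m$ satisfies (i) and (ii).
\end{proof}

\begin{proof}[Proof of Theorem B]
Closed geodesics of the universal cover project to closed geodesics of $M$. Since the cover is finite, only finitely many geometrically distinct ones have the same projection. We may therefore assume that $M$ is simply connected and that $H^2(M;\Q)\neq0$.

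If the algebra $H^*(M;\Q)$ needs at least two generators, then the rational Betti numbers of the free loop space are unbounded \cite{VS76}. The conclusion is then the theorem of Gromoll and Meyer \cite{GM69b}.

Otherwise $H^*(M;\Q)$ is generated by one element, necessarily of degree $2$. It is concentrated in even degrees, so $\chi(M)>0$. By the Hurewicz theorem $\pi_2(M)\cong H_2(M;\Z)$. This group has positive rank and so admits a homomorphism onto $\Z_2$. Such a homomorphism is a class $w\in H^2(M;\Z_2)$ which is non-zero on a sphere. Theorem~A applies.
\end{proof}

\begin{rmk}
The hypotheses enter at separate points. The class $w$ is needed for Proposition~\ref{prop:delay}. The condition $\chi(M)\neq0$ is needed only for \eqref{eq:nonzero}. The invariance of $E$ under $r$ is needed for Lemma~\ref{lem:sgn} and its consequences, and this is what the Katok examples lack.
\end{rmk}

\appendix

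\section{Broken geodesics and localisation}\label{app:loc}

We justify \eqref{eq:loc} by an equivariant version of the usual finite-dimensional approximation \cite[\S16]{Mil63}.

Fix $t>0$. Let $n$ be a multiple of $p$ such that $t/\sqrt n$ is smaller than the injectivity radius of $M$. If $\gamma\in\Lambda^t$, the Cauchy--Schwarz inequality shows that each arc $\gamma|_{[j/n,(j+1)/n]}$ has length less than $t/\sqrt n$.

Let $Y\subset\Lambda^t$ be the set of loops which are geodesic on each of these intervals. Evaluation at the points $j/n$ identifies $Y$ with an open subset of $M^n$, on which $G$ acts smoothly by cyclic permutation of the factors.

For $\lambda\in[0,1]$, replace $\gamma$ on every interval $[j/n,(j+\lambda)/n]$ by the minimising geodesic with the same endpoints. This operation is continuous in $(\lambda,\gamma)$, does not increase $E$, and commutes with $G$. It is thus a $G$-equivariant deformation retraction of $\Lambda^t$ onto $Y$. It lifts to a $G$-equivariant deformation retraction of $\widetilde\Lambda^t$ onto the finite-dimensional manifold $\widetilde Y$, and it restricts to one between the fixed sets.

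Since $p$ is prime, $G$ acts freely outside its fixed set $\widetilde Y^G$. Hence (see \cite[Chapter~VII]{Bre72})
\[
H^k_G(\widetilde Y,\widetilde Y^G;\F_p)\cong H^k(\widetilde Y/G,\widetilde Y^G;\F_p)=0\qquad\text{for }k>\dim Y .
\]
By the exact sequence of the pair, restriction to the fixed set is an isomorphism on $H^k_G$ for $k>\dim Y$. Passing to the $(-1)$-eigenspace of $\iota$ gives \eqref{eq:loc}.

\end{document}
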